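\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\o{\otimes}
\def\Rc{\check R}
\def\End{\mathop{\rm End}}
\def\hd{\mathbin{\nabla}}
\def\sect#1#2{\vspace{0.5cm}\noindent{\bf #1.} {\it #2}\par\vspace{0.3cm}}
\def\st#1{\par\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\Large \bf On the spectral parameters\\[2mm] of regular quantum $R$-matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 1cm
\centerline{{\bf Abstract}}
\vskip .3cm
\noindent
We prove that a regular skew-invertible solution of the quantum Yang-Baxter
equation on $\C^N$, with arbitrary dependence on any number of spectral
parameters, is governed by at most $2\log_2N$ rapidities, each running over an
algebraic curve. The bound is attained for $N=2^a$. For prime $N$ there are at
most two rapidities. Every such solution extends to a solution with crossing
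symmetry, in which each rapidity is either additive or periodic under crossing.
No quasiclassical limit is assumed.

\newpage

\noindent
{\bf 1.}
Belavin and Drinfeld classified the non-degenerate classical $r$-matrices of a
simple Lie algebra \cite{BD1}. The constant ones were quantized by Etingof,
Schedler and Schiffmann \cite{ESS} and by Isaev and Ogievetsky \cite{IO}. The
converse problem is to find how much of the classical picture is forced on an
arbitrary quantum $R$-matrix. It begins with the spectral parameter.
Classically this parameter can always be made additive \cite{BD2}, and it runs
over $\C$, $\C^*$ or an elliptic curve. For the quantum equation
\begin{equation}\label{ybe}
R_{12}(x,y)\,R_{13}(x,z)\,R_{23}(y,z)=R_{23}(y,z)\,R_{13}(x,z)\,R_{12}(x,y)
\end{equation}
this picture fails. The free-fermion model carries two independent parameters on
each line \cite{BBF}, the $R$-matrix of the Hubbard model is not of difference
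form \cite{Sh}, and the chiral Potts model lives on a curve of higher genus
\cite{BPA,BS}. Regular $4\times4$ solutions have been listed \cite{CL}. We know
of no substitute for the Belavin-Drinfeld reduction in arbitrary dimension, and
the aim of this paper is to give one.

Let $R(x,y)\in\End(V\o V)$, $V=\C^N$, and let $t$ denote transposition in the
second factor. We shall see that $x$ and $y$ may be taken on an algebraic
variety $X$. Call an irreducible hypersurface $E\subset X$ a {\it leaf} if
$\det R(x,y)^t=0$ for $x,y\in E$. We prove that the leaves form a one-parameter
family, whatever the dimension of $X$. The coordinates $f_1(x),\dots,f_m(x)$ of
the leaves through $x$ are the {\it rapidities}. All singularities of $R$ and of
its $L$-operators are made of leaves, and a change of $x$ which keeps the
rapidities fixed produces only transfer matrices of finite range. Each rapidity
carries an index $n_j>1$, and
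\begin{equation}\label{main}
n_1\,n_2\cdots n_m=N^2\;,\qquad m\le 2\log_2N\;.
\end{equation}
This is Theorem 1. Theorem 2 and its Corollary show that the only obstruction to
additivity of a rapidity is periodicity of the crossing transformation. These
results describe the parameters of a solution. They are not a list of all
solutions.

Section 2 puts a solution in algebraic form. In Section 3 we attach a divisor to
each irreducible $L$-operator, starting from a theorem of Kang, Kashiwara, Kim
and Oh \cite{KKKO}. The rapidities are constructed in Section 4 and counted in
Section 5. Section 6 treats crossing, and Section 7 contains examples.

Throughout, $N\ge2$ and $P$ is the permutation. The solution is assumed to be
{\it regular}, $R(x,x)=P$, and {\it skew-invertible}, $\det R(x,y)^t\not\equiv0$.
Scalar factors of $R$ play no role.

\sect{2}{Algebraic form of a regular solution.}

Put $\Rc=PR$. Then (\ref{ybe}) reads
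$$
\Rc_{12}(y,z)\,\Rc_{23}(x,z)\,\Rc_{12}(x,y)=
\Rc_{23}(x,y)\,\Rc_{12}(x,z)\,\Rc_{23}(y,z)\;.
$$
An operator $Y$ with $Y_{12}=Y_{23}$ is a scalar. Setting $z=x$ we obtain the
unitarity relation: $\Rc(y,x)\Rc(x,y)$ is a scalar.

Let $\PP$ be the projective space of $\End(V\o V)$. Call $(A,B,C)\in\PP^3$ a
{\it Yang-Baxter triple} if $A_{12}B_{13}C_{23}=C_{23}B_{13}A_{12}$. This
equation is linear in each member. If two members equal $P$, it reduces to
$Y_{12}=Y_{23}$ and determines the third. Hence there is at most one third member
for pairs in a Zariski neighbourhood of $(P,P)$. A linear system of constant
rank has a kernel depending algebraically on its coefficients, so we get the
following rule.

\medskip\noindent
$(*)$ {\it Let two members depend algebraically on a point of an irreducible
variety, and let a third member exist at a dense set of points. On the open set
where the pair lies in the above neighbourhood, the third member exists and is a
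morphism to $\PP$.}

\st{Proposition 1.} {\it Let $R(u,v)$ be a solution holomorphic near the origin
of $\C^k\times\C^k$. Up to a scalar it equals ${\cal R}(\phi(u),\phi(v))$, where
$\phi$ is a holomorphic map with Zariski dense image in an irreducible algebraic
variety $X$, and ${\cal R}$ is a rational solution on $X\times X$, defined and
equal to $P$ at all points of the diagonal.}

\st{Proof.} Let $\phi(u)\in\PP$ be the class of $R(0,u)$, and let $\bar X$ be the
Zariski closure of the image of $\phi$. It is irreducible. Apply $(*)$ to the
triples $(R(0,u),R(0,v),R(u,v))$. This gives a morphism ${\cal R}$ on an open
set $\Omega\subset\bar X\times\bar X$ containing $(P,P)$. It satisfies
(\ref{ybe}) by density. Since $(x,x,P)$ is always a Yang-Baxter triple, we may
take $X=\{x:(x,x)\in\Omega\}$ and normalize by
${\rm tr}\,P{\cal R}=N^2$. $\bullet$

\medskip
From now on $R$ is such a rational solution. Let $\Sigma\subset X\times X$ be the
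closure of the zero set of $\det R^t$. It contains the diagonal, because $P^t$
has rank one. After removing a proper closed subset we may assume that $X$ is
smooth and that $\Sigma$ contains no fibre $X\times\{x\}$ or $\{x\}\times X$. The
letter $U$ will denote a small connected neighbourhood of a point of $X$, in the
usual topology, such that $R$ is holomorphic and invertible on $U\times U$.

\sect{3}{$L$-operators and their divisors.}

A {\it module} is a finite-dimensional space $M$ with a rational, generically
invertible $L$-operator $L_M(z)\in\End(V\o M)$, $z\in X$:
\begin{equation}\label{rll}
R_{12}(z,w)\,L_{13}(z)\,L_{23}(w)=L_{23}(w)\,L_{13}(z)\,R_{12}(z,w)\;.
\end{equation}
Submodules and morphisms are taken with respect to the matrix elements of
$L_M(z)$. Let $T_M(z):V\o M\to M\o V$ be $L_M(z)$ followed by the permutation.
The tensor product is defined by $T_{M\o M'}=(1\o T_{M'})(T_M\o1)$, and the unit
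${\bf 1}$ has $L=1$. The module $V_y$ is $V$ with $L(z)=R(z,y)$. Relation
(\ref{rll}) says that $T_M(w):V_w\o M\to M\o V_w$ is a morphism.

If $L_M^t$ is generically invertible, the dual space becomes a module $M^*$ with
$L_{M^*}=(L_M^t)^{-1}$. Its submodules are the annihilators of those of $M$.
Transposes of morphisms are morphisms, $(M\o M')^*=M'^*\o M^*$, and the pairing
$M^*\o M\to{\bf 1}$ is a morphism. All $V_y^*$ exist.

By unitarity $R^{-1}$ is again a regular skew-invertible solution. The operators
$L_M^{-1}$ are its $L$-operators, with the same submodules and with the order of
tensor products reversed. Thus every statement below has a {\it mirror image}.

The {\it support} in $M$ of a subspace $Y\subset M\o M'$ is the smallest
$K\subset M$ with $Y\subset K\o M'$. The support $K'$ in $M'$ is defined in the
same way.

\st{Lemma 1.} {\it The supports of a submodule are submodules. If $S$ is simple
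and $f:M_1\to M_2\o S$, $g:S\o M_3\to M_4$ are non-zero morphisms, then
$(1\o g)(f\o1)\ne0$.}

\st{Proof.} For a submodule $Y$ and general $z$ we have
$(T_M\o1)(V\o Y)=(1\o T_{M'}^{-1})(Y\o V)$. The right side lies in $K\o V\o M'$
and the left side in $M\o V\o K'$. Contraction with linear forms on $M'$ gives
$T_M(V\o K)\subset K\o V$. Contraction with forms on $M$ gives
$T_{M'}^{-1}(K'\o V)\subset V\o K'$. The last claim holds because the image of
$f$ has support $S$. $\bullet$

\medskip
A {\it chain} is a module $W=W_y=V_{y_1}\o\cdots\o V_{y_n}$ with all $y_i\in U$.
Its isomorphism class does not depend on the order of the points $y_i$. For
$z\in X^n$ let $T_M(z):W_z\o M\to M\o W_z$ be the product of the $T_M(z_i)$. The
operator $T_W(y)$ is a non-zero scalar. Indeed, it is a square array of matrices
$\Rc(y_i,y_j)$, in which the layer $i=j$ is the identity and the other layers
cancel in pairs by unitarity.

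\st{Lemma 2.} {\it Let $M$ be simple and $W$ a chain. The morphisms
$M\o W\to W\o M$ form a one-dimensional space, spanned by a map $r_{M,W}$. Its
kernel is the unique maximal submodule of $M\o W$. In particular (take
$M={\bf 1}$) chains are simple.}

\st{Proof.} Let $r$ be the leading Laurent coefficient of $T_M(z)^{-1}$ along a
general holomorphic arc through $z=y$. It is a non-zero morphism. Up to a common
scalar, the leading coefficients of $T_{M\o W}^{-1}$ and $T_{W\o M}^{-1}$ are
$r\o1$ and $1\o r$.

For a submodule $Y\subset M\o W$ we get $r(Y)\o W\subset W\o Y$. Hence
$K\o W\subset Y$, where $K$ is the support of $r(Y)$ in $M$. If $Y$ is proper,
then $K\neq M$, so $K=0$ and $r(Y)=0$. Thus ${\rm Ker}\,r$ is the unique maximal
submodule.

For any morphism $f:M\o W\to W\o M$ we get $(1\o r)(f\o1)=(1\o f)(r\o1)$.
Contract with linear forms on the first factor. Since ${\rm Im}\,r$ has support
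$M$, we find ${\rm Im}\,f\subset{\rm Im}\,r$. The latter module is simple, so $f$
is a multiple of $r$ by Schur's lemma. $\bullet$

\medskip
We denote the simple quotient of $M\o W$ by $M\hd W$. The mirror image of
$r_{M,W}$ is $r'_{M,W}:W\o M\to M\o W$.

\st{Lemma 3.} {\it Let $M$ be simple. Near any point $x\in X$ there are scalar
multiples $r_M(z)$ of $T_M(z)^{-1}$ and $r'_M(z)$ of $T_M(z)$ which are
holomorphic and non-zero at $x$.}

\st{Proof.} The condition that $f:M\o V_z\to V_z\o M$ be a morphism is a system
of linear equations, indexed by general points $w\in U$, with coefficients
holomorphic at $z=x$. By Lemma 2, finitely many of them cut out a line at $z=x$.
Their solution space has dimension at most one near $x$, and it contains
$T_M(z)^{-1}$ for general $z$. So it is a line bundle, and $r_M$ is a local
generator. The mirror argument gives $r'_M$. $\bullet$

\medskip
We have $r_Mr'_M=\varphi_M\cdot1$, where the function $\varphi_M$ is defined up
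to a unit. These functions define an effective divisor $D(M)$ on $X$. By Lemma 2,
$$
x\notin D(M)\iff r_M(x)\mbox{ is invertible}\iff M\o V_x\mbox{ is simple}\;.
$$
By Lemmas 1 and 2, $r_{M,W}$ is the product of the $r_M(y_i)$, up to a scalar.
Likewise $r_{M\o M',W}=(r_{M,W}\o1)(1\o r_{M',W})$ if $M\o M'$ is simple.

\st{Lemma 4.} {\it Let $M$ be simple, $y\in U$ and $S=M\hd V_y$. The divisor
$D(M)-D(S)$ is effective on $U$. It passes through $y$ if $D(M)$ does.}

\st{Proof.} Near any point of $U$ the operators
$$
(1\o\Rc(z,y))(r'_M(z)\o1)\;,\qquad (r_M(z)\o1)(1\o\Rc(z,y)^{-1})
$$
are holomorphic multiples of $T_{M\o V_y}^{\pm1}$, and their product is
$\varphi_M$. By Lemma 3 they induce on the quotient $S$ operators $a\,r'_S$ and
$b\,r_S$ with holomorphic $a,b$. Hence $\varphi_M=ab\,\varphi_S$. At $z=y$ the
first operator is $r'_M(y)\o1$. If $\varphi_M(y)=0$, the image of $r'_M(y)$ lies
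in ${\rm Ker}\,r_M(y)$, which is the kernel of $M\o V_y\to S$. So $a(y)=0$.
$\bullet$

\st{Remark.} For quantum affine algebras and quiver Hecke algebras, Lemma 2 is
due to Kang, Kashiwara, Kim and Oh \cite{KKKO,KKKO2}, and our proof follows
theirs. The multiplicities of $D(M)$ correspond to the invariant $\mathfrak d$ of
\cite{KKKO2,KKOP}, where its decrease is also established. Lemma 3 is what makes
these tools work when $\dim X>1$: it excludes indeterminacy in codimension two.

\sect{4}{Leaves and rapidities.}

Fix $x\in X$. On $U$ the points of $D(V_x^*)$ are the zeros of
$z\mapsto\det R(z,x)^t$, and $x$ is one of them. Take $U$ so small that
$$
D(V_x^*)=d_1E_1+\dots+d_mE_m\quad\mbox{on }U\;,\qquad d=d_1+\dots+d_m\;,
$$
where the $E_j$ are distinct prime divisors through $x$. Let $W_j$ be a chain of
$d_j$ points of $E_j$, none of which lies on another $E_i$.

\st{Proposition 2.} {\it Let $W=W_1\o\cdots\o W_m$, or let $W=V_y^{\o d}$ with
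$y\in U\cap E_1\cap\dots\cap E_m$. Put $M=V_x^*\hd W$. Then}
\begin{equation}\label{div}
W\simeq M\o V_x\simeq V_x\o M\;.
\end{equation}

\st{Proof.} By uniqueness of the simple quotient, $M$ is obtained from $V_x^*$ by
applying the operations $S\mapsto S\hd V_{y_i}$ for the points $y_i$ of $W$, one
at a time. By Lemma 4 no multiplicity of an $E_j$ ever grows. In the first case
each point of $W_j$ lowers the multiplicity of $E_j$, as long as it is positive.
In the second case each point lowers the sum of the multiplicities, as long as it
is positive. In both cases $x\notin D(M)$.

So $M\o V_x\simeq V_x\o M$ is simple. It is a quotient of
$V_x^*\o W\o V_x\simeq V_x^*\o V_x\o W$. The pairing maps this module onto the
simple module $W$, and by Lemma 2 it has only one simple quotient. $\bullet$

\medskip
Recall that a leaf is a prime divisor $E$ with $E\times E\subset\Sigma$.

\st{Proposition 3.} {\it For any simple module $B$, all components of $D(B)$ are
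leaves. The leaves through $x$ are $E_1,\dots,E_m$.}

\st{Proof.} Let $x\in D(B)$, and suppose that no $E_j$ is contained in $D(B)$.
Then the points of all $W_j$ can be chosen outside $D(B)$, so that
$B\o W\simeq B\o V_x\o M$ is simple. Hence $B\o V_x$ is simple, which contradicts
$x\in D(B)$. Thus some $E_j$ lies in $D(B)$.

Now let $x$ be a general point of a component $E$ of $D(B)$. Then this $E_j$ is
$E$, so $E\times\{x\}\subset\Sigma$. Therefore $E$ is a leaf. Taking $B=V_x^*$
shows that each $E_j$ is a leaf. Conversely, $\det R(z,x)^t$ vanishes on every
leaf through $x$. $\bullet$

\medskip
Leaves are components of fibres of $\Sigma$. So they have bounded degree in a
projective closure of $X$, and they form a constructible subset $C$ of a Chow
variety. The incidence set $\{(x,E):x\in E\}$ maps onto $X$ with finite fibres,
and onto $C$ with fibres of dimension $\dim X-1$. Hence $\dim C=1$. We discard
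the isolated points of $C$ and call the smooth projective model of the rest the
{\it rapidity curve}. It may be disconnected.

Near a general point the incidence set consists of $m$ graphs. They define
algebraic functions $f_1,\dots,f_m$ with values in $C$, the {\it rapidities}. The
leaves are their level sets, and $df_i\wedge df_j\ne0$ for $i\ne j$.

We need one more property of a general point. Call two distinct leaves $E,E'$
{\it linked} if $E\times E'\subset\Sigma$. The fibres of $\Sigma$ are proper
closed subsets, so each $E$ is linked with finitely many $E'$. Linked pairs
therefore form a family of dimension at most one, and their intersections
$E\cap E'$ fill a set of dimension at most $\dim X-1$. Thus {\it no two leaves
through a general point are linked}.

\st{Remark.} Take $B=V_y$ in Proposition 3. The points $x$ at which no scalar
multiple of $R(x,y)$ is invertible form a union of leaves. By unitarity the same
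holds with $x$ and $y$ exchanged. So each family of singularities of $R$ is an
algebraic relation between one rapidity of $x$ and one rapidity of $y$.

\sect{5}{The number of rapidities.}

For a simple module $A$ and a chain $W$ put
$$
\mu(A,W)=\frac{{\rm rank}\;r_{A,W}}{\dim A\,\dim W}
=\frac{\dim(A\hd W)}{\dim A\,\dim W}\;.
$$
In general, the {\it relative rank} of a square matrix will mean its rank divided
by its size.

\st{Lemma 5.} {\it Let $A,A'$ be simple and let $W,W'$ be chains.

\smallskip\noindent
{\rm (a)} $(\dim A)^{-2}\le\mu(A,W\o W')\le\mu(A,W)$. The second inequality is an
equality if no point of $W'$ lies in $D(A)$.

\smallskip\noindent
{\rm (b)} If $A\o A'$ is simple, then
$$
\mu(A\o A',W\o W)\le\mu(A,W)\,\mu(A',W)\le\mu(A\o A',W)\;.
$$
{\rm (c)} Let a chain $W_y$ be isomorphic to $K\o K'$ and to $K'\o K$, with $L_K$
holomorphic and invertible on $U$. Then $A=K^*$ exists, and}
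$$
\mu(A,W\o W')\ge\mu(A,W)\,\mu(A,W')\;.
$$

\st{Proof.} (a) The image of $r_{A,W}$ has support $W$, so
$\dim W\le\dim A\cdot{\rm rank}\,r_{A,W}$. This holds for every chain and gives
the first inequality. The rest follows from
$r_{A,W\o W'}=(1\o r_{A,W'})(r_{A,W}\o1)$.

(b) The map $r_{A\o A',W\o W}$ is a product of three layers, and the middle one
is $r_{A,W}\o r_{A',W}$. This gives the first inequality. For the second, write
$W=W_y$ and consider, for $z\in U^n$, the composition
$$
A\o W_z\o A'\o W\to A\o W_z\o W\o A'\to A\o W\o W_z\o A'\to W\o A\o W_z\o A'
$$
of $r_{A',W}$, $T_{W_z}(y)^{-1}$ and $r_{A,W}$. For general $z$ there is an
isomorphism of modules $W_z\o A'\simeq A'\o W_z$. It conjugates this composition
to the one for the order $A\o A'\o W_z$, whose relative rank is $\mu(A\o A',W)$.
At $z=y$ the middle map is a scalar and the composition is $r_{A,W}\o r_{A',W}$.
The rank at a special point is at most the general rank.

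(c) The invertible operator $L_{W_y}^t$ is conjugate to the product of $L_K^t$
and $L_{K'}^t$, so $A=K^*$ and $A'=K'^*$ exist. Put $B_z=W_z^*$. Transposing
$T_K(z)^{-1}$ we get isomorphisms $\sigma_z:A\o B_z\to B_z\o A$, holomorphic in
$z\in U^n$. Consider the composition
$$
A\o W\o B_z\o W'\to W\o A\o B_z\o W'\to W\o B_z\o A\o W'\to W\o B_z\o W'\o A
$$
of $r_{A,W}$, $\sigma_z$ and $r_{A,W'}$. For general $z$ the map $r_{B_z,W}$ is
invertible. Since $\sigma_z$ is a morphism,
$$
(1\o\sigma_z)(r_{A,W}\o1)(1\o r_{B_z,W})=
(r_{B_z,W}\o1)(1\o r_{A,W})(\sigma_z\o1)\;.
$$
So our composition differs from $1_{B_z}\o r_{A,W\o W'}$ by invertible factors,
and its relative rank is $\mu(A,W\o W')$.

At $z=y$ identify $B_y$ with $A\o A'$, and choose an isomorphism
$\sigma':A\o A'\to A'\o A$. The module $A\o B_y=(W_y\o K)^*$ is simple, because
$D(K)$ does not meet $U$. By Schur's lemma $\sigma_y$ is a multiple of
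$1_A\o\sigma'$. The composition is then the tensor product of $r_{A,W}$ and
$(1\o r_{A,W'})(\sigma'\o1)$, of relative rank $\mu(A,W)\mu(A,W')$. We conclude
as in (b). $\bullet$

\st{Theorem 1.} {\it Let $R$ be a regular skew-invertible solution on $\C^N$, and
let $x\in X$ be a general point with rapidities $f_1,\dots,f_m$.

\smallskip\noindent
{\rm (a)} The indices $n_j=1/\mu(V_x^*,W_j)$, for general chains $W_j$ as in
Section 4, satisfy $n_j>1$ and $n_1\cdots n_m=N^2$.

\smallskip\noindent
{\rm (b)} $m\le2\log_2N$. If $N=\ell^a$ with $\ell$ prime, then every $n_j$ is a
power of $\ell$ and $m\le2a$.

\smallskip\noindent
{\rm (c)} If $y$ is close to $x$ and has the same rapidities, there are
invertible operators $F,H$ on $V^{\o d}$ such that}
\begin{equation}\label{circ}
\Rc_{d,d+1}(x,y)\cdots\Rc_{23}(x,y)\,\Rc_{12}(x,y)=(F\o1)(1\o H)\;.
\end{equation}

\st{Proof.} Let $W=W_1\o\cdots\o W_m$, and let $M$ be as in (\ref{div}). By
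Lemma 5(a), for any simple $A$ and any chain $W'$ the limit
$$
\pi(A,W')=\lim_{k\to\infty}\mu(A,W'^{\o k})\ge(\dim A)^{-2}
$$
exists. Put
$$
c(A)=\frac{\pi(A,W)}{\pi(A,W_1)\cdots\pi(A,W_m)}\;.
$$
By Lemma 5(b), $c(A\o A')=c(A)c(A')$ whenever $A\o A'$ is simple. By (\ref{div})
the operator $L_M$ is holomorphic and invertible on $U$. So Lemma 5(c) applies to
$K=V_x$ and to $K=M$, and gives $c(V_x^*)\ge1$ and $c(M^*)\ge1$.

The leaves through $x$ are not linked. Hence, for a general choice of the chains,
no point of $W_j$ lies in $D(W_i^*)$ when $i\ne j$. By Lemma 5(a),
$\pi(W_i^*,W)=\pi(W_i^*,W_i)$ and $\pi(W_i^*,W_j)=1$. Thus $c(W_i^*)=1$. The dual
of (\ref{div}) now gives
$$
c(V_x^*)\,c(M^*)=c(W^*)=c(W_1^*)\cdots c(W_m^*)=1\;.
$$
Therefore $c(V_x^*)=1$, that is,
\begin{equation}\label{ind}
\pi(V_x^*,W)=\pi(V_x^*,W_1)\cdots\pi(V_x^*,W_m)\;.
\end{equation}

By (\ref{div}), $\mu(V_x^*,W)=\dim M/(N\dim W)=N^{-2}$. This is the least
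possible value, so the left side of (\ref{ind}) is $N^{-2}$. As in the proof of
Proposition 2, the divisor $D(V_x^*\hd W_j)$ avoids the points of $W_j$. So
$(V_x^*\hd W_j)\o W_j^{\o k}$ is simple for all $k$, and
$\pi(V_x^*,W_j)=1/n_j$. This proves the product formula.

Define $\mu'$ and $\pi'$ with $r'$ in place of $r$. The proofs of Lemma 5 and of
(\ref{ind}) apply to them, with the order of all tensor factors reversed. Writing
$\pi'_j=\pi'(V_x^*,W_j)>0$, we get $\pi'_1\cdots\pi'_m\ge N^{-2}$. The points of
$W_j$ lie in $D(V_x^*)$, so $r_{V_x^*,W_j}\,r'_{V_x^*,W_j}=0$. Comparing ranks,
$$
1/n_j+\pi'_j\le1\;.
$$
Hence $n_j>1$ and $\pi'_j/n_j\le1/4$. The product over $j$ gives
$N^{-4}\le4^{-m}$, which is the bound in (b).

Next, $n_j=N^{d_j+1}/k_j$ with the integer $k_j=\dim(V_x^*\hd W_j)$. By (a) the
product of the $k_j$ is a power of $N$. If $N=\ell^a$, each $k_j$ and hence each
$n_j$ is a power of $\ell$. Since $n_j>1$, we get $m\le2a$.

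Finally, in case (c) Proposition 2 gives an isomorphism $H:V_y^{\o d}\to M\o V_x$
for a suitable $M$. The left side of (\ref{circ}) is the operator $T(x)$ of
$V_y^{\o d}$, while $T_{M\o V_x}(x)=T_M(x)\o1$. So (\ref{circ}) holds with
$F=H^{-1}T_M(x)$, once $M$ is identified with $V^{\o(d-1)}$ as a vector space.
$\bullet$

\st{Remark.} By (\ref{circ}), the product of the matrices $\Rc(x,y)$ along any
number of blocks of $d$ sites collapses to two layers of non-overlapping
operators. Such a product has a range independent of the length of the chain. It
has the normal form known for matrix product unitaries \cite{CPSV}. In this sense
at most $2\log_2N$ spectral parameters contribute to the dynamics.

\sect{6}{Crossing and the difference property.}

Put $\kappa(L)=(L^t)^{-1}$. The crossing transformation is $\kappa^2$. We first
show that it can be iterated in both directions.

\st{Proposition 4.} {\it For every simple module $M$ the operators $L_M^t$ and
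$(L_M^{-1})^t$ are generically invertible.}

\st{Proof.} By mirror symmetry it suffices to treat $L_M^t$. Call a {\it weak
module} a space $B$ with a rational operator $\bar L_B$, possibly degenerate,
which satisfies the relation obeyed by inverses of $L$-operators. Tensor products
are given by $\bar L_{B\o B'}=\bar L_B\bar L_{B'}$, and $\bar L_B(w)$ defines a
morphism $B\o V_w\to V_w\o B$. The space $B=M^*$ with $\bar L_B=L_M^t$ is a
simple weak module, and the canonical map ${\bf 1}\to M\o B$ is a morphism.
Suppose that $\bar L_B$ is degenerate.

Let $S$ be a simple quotient of $B\o W$, where $W$ is a chain of length $n$. The
canonical maps ${\bf 1}\to M\o B$ and ${\bf 1}\to W\o W^*$ give non-zero, hence
injective, morphisms
$$
W\to M\o S\;,\qquad B\to S\o W^*\;.
$$
The first shows that $\dim S\ge N^n/\dim M$. The second shows that $\bar L_S$ is
non-zero and degenerate. So for general $w\in U$ the kernel $Y$ of
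$S\o V_w\to V_w\o S$ is a non-zero proper submodule.

The module $V_w$ is the dual of the module $V'$ with $L=(R(z,w)^{-1})^t$. The
pairing $V_w\o V'\to{\bf 1}$ gives a non-zero, hence surjective, morphism
$Y\o V'\to S$. Thus $\dim Y\ge\dim S/N$. A simple quotient of $(S\o V_w)/Y$ has
dimension at most $(N-1/N)\dim S$, and it is a quotient of $B\o W\o V_w$.
Starting from $S=B$ we obtain $N^n/\dim M\le(N-1/N)^n\dim M$ for all $n$, which
is absurd. $\bullet$

\medskip
Duals of simple modules are simple, so all $\kappa^kR$, $k\in\mathbb Z$, are
defined and generically invertible. Put $R_n=\kappa^{2n}R$. If $(A,B,C)$ is a
Yang-Baxter triple, transposition in the third space and inversion show that
$(A,\kappa B,\kappa C)$ is one. The same operation in the first space, applied
twice, gives the triple $(\kappa^2A,\kappa^2B,C)$. These steps are reversible.
Hence
\begin{equation}\label{trip}
\bigl(R_n(x,y),\,R_{n+k}(x,z),\,R_k(y,z)\bigr)
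\end{equation}
is a Yang-Baxter triple for all integers $n,k$.

\st{Theorem 2.} {\it There are a connected commutative algebraic group $G$, an
element $\rho\in G$, an integer $p\ge1$ and a rational function $R(x,y;a)$ on
$X\times X\times G$ such that, up to scalars,
$$
R(x,y;0)=R(x,y)\;,\qquad \kappa^{2p}R(x,y;a)=R(x,y;a+\rho)\;,
$$
and $\hat R((x,a),(y,b))=R(x,y;b-a)$ is a regular skew-invertible solution on a
dense open subset of $X\times G$. Each component of the rapidity curve of
$\hat R$ is of one of two kinds.

\smallskip\noindent
{\rm (i)} {\rm Additive:} it has an open $G$-orbit, which is $\C$, $\C^*$ or an
elliptic curve, and on which $G$ acts by translations.

\smallskip\noindent
{\rm (ii)} {\rm Periodic:} it is fixed pointwise by $G$, and in particular by the
crossing shift $\rho$. Every component of genus greater than one is of this
kind.}

\st{Proof.} Take $U$ so small that $(*)$ applies to any two values of $R$ on
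$U\times U$. Choose $x_0,y_0,z_0\in U$ outside countably many proper
subvarieties, so that all $\kappa^kR$ are defined and invertible at each pair of
these points.

The birational map $\kappa^2$ of $\PP$ is a local isomorphism at each point of
the orbit $\{R_n(x_0,y_0)\}$. Some point of the orbit is smooth on its Zariski
closure, hence all are. So $\kappa^2$ permutes the components of the closure
cyclically. Therefore, for some $p\ge1$, the points $\eta_n=R_{pn}(x_0,y_0)$ have
an irreducible closure $Y$.

Apply $(*)$ to the following instances of (\ref{trip}), solving for the middle
member:
$$
\bigl(\eta_n,\,R_{pn}(x_0,y),\,R(y_0,y)\bigr)\;,\qquad
\bigl(R(x,x_0),\,R_{pn}(x,y),\,R_{pn}(x_0,y)\bigr)\;.
$$
We obtain a rational map $\Phi:X\times X\times Y\to\PP$, defined on
$U\times U\times\{\eta_0\}$, with $\Phi(x,y,\eta_n)=R_{pn}(x,y)$. Here and below
such formulas hold when the $\eta$'s lie in a suitable Zariski neighbourhood of
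$\eta_0$, or of $(\eta_0,\eta_0)$. The points $\eta_n$, or their pairs, are still
dense there.

Next use the triples
$$
\bigl(R_{pn}(x_0,z_0),\,\eta_l,\,R_{p(l-n)}(z_0,y_0)\bigr)\;,\qquad
\bigl(R(x_0,z_0),\,\eta_{l-n},\,R_{p(l-n)}(z_0,y_0)\bigr)\;,
$$
solving the first for its last member and the second for its middle member. This
gives a rational map $s:Y\times Y\to Y$, defined at $(\eta_0,\eta_0)$, with
$s(\eta_n,\eta_l)=\eta_{l-n}$.

Put $\eta+\eta'=s(s(\eta,\eta_0),\eta')$, so that $\eta_n+\eta_l=\eta_{n+l}$. By
density this law is commutative and associative, and
$(\eta,\eta')\mapsto(\eta,\eta+\eta')$ is birational, with inverse given by $s$.
Weil's theorem \cite{We} states that a variety with such a law is birational,
compatibly with the law, to a connected algebraic group. Let $\theta:G\to Y$ be
this birational map. For general $b$ the identity
$\theta(a)=s(\theta(b),\theta(a+b))$ shows that $\theta$ is defined at $0$, with
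$\theta(0)=\eta_0$.

Put $R(x,y;a)=\Phi(x,y,\theta(a))$. It equals $R(x,y)$ at $a=0$, so $\hat R$ is
regular and skew-invertible. It satisfies (\ref{ybe}) by (\ref{trip}) and
density. Again by density,
$$
\kappa^{2p}\Phi(x,y,\eta)=\Phi(x,y,\kappa^{2p}\eta)\;,\qquad
\kappa^{2p}(\eta+\eta')=\kappa^{2p}\eta+\eta'\;.
$$
By the second formula $\kappa^{2p}$ acts on $G$ as a translation by some $\rho$.
The first formula is then the crossing relation.

Translations by $G$ preserve $\hat R$, so they permute its leaves. Thus $G$ acts
on each component of the rapidity curve. If the action is not trivial, it has an
open orbit. This orbit is a one-dimensional quotient group of $G$, hence $\C$,
$\C^*$ or an elliptic curve. $\bullet$

\medskip
The Belavin-Drinfeld condition of non-degeneracy has a direct analogue. Call $R$
{\it non-degenerate} if at a general point some Hamiltonian density
$h=\partial_y\Rc(x,y)|_{y=x}$ projects to a non-degenerate tensor in
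$sl(V)\o sl(V)$. The following is the quantum form of the theorem of \cite{BD2}.

\st{Corollary.} {\it A non-degenerate solution has exactly one rapidity. Near a
general point of the diagonal, up to scalars, either
$$
\Rc(x,y)=(g_1\o g_2)\;\Rc_0(u(y)-u(x))\;(g_3\o g_4)\;,
$$
where $u$ is a holomorphic function and $R_0$ is a regular solution of difference
form, or
$$
\kappa^{2p}R(x,y)=(g_1\o g_2)\,R(x,y)\,(1\o g_2^{-1})
$$
for some $p\ge1$. Here the $g_i\in GL(V)$ may depend on $x$ and $y$.}

\st{Proof.} Up to a relabelling of indices, $R^t$ is the matrix of the tensor
$\Rc\in\End V\o\End V$. Along an arc $z(\varepsilon)$ through $x$ this tensor is
$1\o1-\varepsilon h+\cdots$. Non-degeneracy implies that $(R^t)^{-1}$ has a simple
pole at $\varepsilon=0$. So $D(V_x^*)$ has multiplicity one at $x$, and $m=d=1$.
The same holds for $\hat R$ on a $G$-invariant open set.

By Proposition 2, nearby points $\hat y,\hat y'$ of one leaf satisfy
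$V_{\hat y'}\simeq V_{\hat y}\o\chi$ with $\dim\chi=1$. This is an equivalence
relation, so it holds along connected pieces of leaves. Explicitly,
\begin{equation}\label{dress}
\hat R(\hat z,\hat y')=(k(\hat z)\o g)\,\hat R(\hat z,\hat y)\,(1\o g^{-1})
\end{equation}
with $k(\hat z),g\in GL(V)$. Unitarity gives a similar formula in the first
argument.

If the rapidity is periodic, $\{y\}\times G$ lies in a leaf. Formula
(\ref{dress}) for $(y,0)$ and $(y,\rho)$ is the second alternative.

If it is additive, take a general $x_1$ and $\xi\in{\rm Lie}\,G$ such that the
curve $(x_1,\exp u\xi)$ is transversal to the leaves. Put
$R_0(u)=R(x_1,x_1;\exp u\xi)$. Define $u(x)$ by requiring that $(x,0)$ and
$(x_1,\exp u(x)\xi)$ lie on one leaf. Applying (\ref{dress}) in both arguments
gives the first alternative. $\bullet$

\st{Remark.} The symmetry (\ref{trip}), and the idea of producing a spectral
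parameter from its orbits, are due to Bellon, Maillard and Viallet \cite{BMV}.
Maillard \cite{Ma} argued that an infinite inversion group rules out curves of
higher genus. Theorem 2 proves a statement of this kind for every $N$ and any
number of parameters. The passage to $X\times G$ is needed because crossing can
lead out of the given family.

\sect{7}{Examples.}

\noindent
{\bf i) One parameter.}\\
Let $\Rc$ be the Hecke matrix given by a Belavin-Drinfeld triple for $sl(N)$
\cite{ESS,IO}. Then $y\Rc-x\Rc^{-1}$ is, up to a scalar, a regular solution on
$X=\C^*$. The leaves are points, $m=1$ and $n_1=N^2$.

For Yang's solution $R=(y-x)+P$ one finds $\kappa^2R=(y-x+N)+P$ up to a scalar.
Here $G=\C$, $\rho=N$ and the rapidity is additive.

\vspace{0.3cm}\noindent
{\bf ii) Free fermions} (see \cite{BBF,BN}).\\
For $x=(\alpha,\beta)$ and $y=(\alpha',\beta')$, with $\alpha\ne\beta$ and
$\alpha'\ne\beta'$, take
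$$
\Rc(x,y)=\begin{pmatrix}
\alpha-\beta'&0&0&0\\
0&\alpha-\beta&\alpha'-\alpha&0\\
0&\beta'-\beta&\alpha'-\beta'&0\\
0&0&0&\alpha'-\beta
\end{pmatrix}.
$$
Then
$$
\det R^t=\pm(\alpha-\alpha')^2(\beta-\beta')^2\;,\qquad
\det\Rc=(\alpha-\beta')^2(\alpha'-\beta)^2\;.
$$
The rapidities are $\alpha$ and $\beta$, with $n_1=n_2=2$. The singularities
relate a rapidity of $x$ to a rapidity of $y$, as in Section 4. Up to a scalar,
$\kappa^2$ only changes the signs of the entries $\alpha-\beta$ and
$\alpha'-\beta'$. So both rapidities are periodic.

\vspace{0.3cm}\noindent
{\bf iii) Sharpness.}\\
The tensor product of solutions on $X_1$ and $X_2$ is a solution on
$X_1\times X_2$. Its $\det R^t$ is a product of powers of the two determinants,
so its rapidities are those of the factors. The product of $a$ copies of example
ii) has $N=2^a$ and $2a$ independent rapidities. Thus the bound (\ref{main}) is
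attained.

For prime $N$ the bound is two. This is the number of points of the spectral
curve carried by a line of the chiral Potts $R$-matrix \cite{BS}. By Theorem 1,
no regular skew-invertible solution of prime size has more rapidities.

\end{document}
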